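\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{qst}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\zt}{\zeta}
\newcommand{\et}{\eta}
\newcommand{\ld}{\lambda}
\newcommand{\sm}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\ps}{\psi}
\newcommand{\om}{\omega}
\newcommand{\Th}{\Theta}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ls}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\OT}{\mathcal{O}_2}
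\newcommand{\OI}{\mathcal{O}_{\infty}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Classification of actions on nonsimple C*-algebras]{Classification
of dynamical systems on nonsimple nuclear C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify group actions on separable nuclear C*-algebras
with arbitrary primitive ideal space.
The main results are these:
\begin{itemize}
\item
Amenable, isometrically shift-absorbing actions
of a second countable locally compact group on stable algebras
are classified up to cocycle conjugacy
by ideal-related equivariant KK-theory.
Every invertible class comes from a cocycle conjugacy.
\item
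For a countable group acting on an $\mathcal{O}_{\infty}$-stable algebra,
shift absorption is equivalent to a freeness condition
on irreducible representations.
\item
For a countable torsion free amenable group
acting on a stable $\mathcal{O}_2$-stable algebra,
an action satisfying this condition is determined
by what it does to the primitive ideal space.
\end{itemize}
The freeness condition always holds for a minimal automorphism
of a nonsimple prime C*-algebra.
We thus classify all such automorphisms
of stable separable nuclear $\mathcal{O}_{\infty}$-stable algebras.
\end{abstract}

\maketitle

Kirchberg and Phillips~\cite{KP} constructed minimal actions
of noncompact groups on nuclear C*-algebras which are prime but not simple.
They first choose an action on a non-Hausdorff space $\Xi (P)$,
and then lift it to an algebra having this primitive ideal space.
Here we ask when two lifts are the same.
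The answer is a general classification theorem,
which restricts neither the primitive ideal space
nor the action of the group on it.

Our results are as follows.
All algebras in this list are separable, nuclear, and stable.
\begin{enumerate}
\item\label{I_Cl}
Let $G$ be a second countable locally compact group.
Let $\af$ and $\bt$ be amenable, isometrically shift-absorbing actions
of $G$ on $A$ and~$B$,
and suppose that $\Prim (A)$ and $\Prim (B)$
are identified with the same $G$-space~$X$.
Then every invertible element of $KK^G (X; A, B)$
is the class of a cocycle conjugacy.
(See Theorem~\ref{T_Main}, which also covers unital algebras.)
\item\label{I_Fr}
If $G$ is countable and $A$ is $\OI$-stable,
then $\af$ is isometrically shift-absorbing
if and only if every proper ideal of $A$ is an intersection of kernels
of irreducible representations with trivial stabilizer.
We call such actions hereditarily free.
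(See Theorem~\ref{T_Free}.)
\item\label{I_Z}
Hereditarily free automorphisms of $\OI$-stable algebras
are classified by the induced homeomorphism of~$X$
together with ordinary ideal-related KK-theory.
This applies to every minimal automorphism of a nonsimple prime algebra.
(See Proposition~\ref{P_Min} and Theorem~\ref{T_Z}.)
\item\label{I_O2}
If $G$ is countable, torsion free, and amenable,
then hereditarily free actions of $G$ on $\OT$-stable algebras
are classified by the action on the primitive ideal space.
(See Theorem~\ref{T_O2}.)
For such~$G$, and for free actions on~$P$,
the lifts of~\cite{KP} are therefore unique up to cocycle conjugacy.
(See Corollary~\ref{C_KP}.)
\end{enumerate}
Proposition~\ref{P_Min} also answers Question~6.22 of~\cite{KP}.

Three cases of~(\ref{I_Cl}) were known.
For the trivial group,
it is the classification theorem of Kirchberg~\cite{Kb} and Gabe~\cite{Gb2}.
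When $X$ is a point,
it is the dynamical Kirchberg-Phillips theorem
of Gabe and Szab\'{o}~\cite{GS}.
For actions which absorb the trivial action on~$\OT$,
so that the KK-groups vanish,
it is due to Pagliero and Szab\'{o}~\cite{PS}.
We do not know of an earlier proof of the general case.
For simple algebras,
(\ref{I_Fr}) goes back to Izumi and Matui~\cite{IM} (see also~\cite{GS}),
and (\ref{I_Z}) to Nakamura~\cite{Nk}.
The new point in~(\ref{I_O2}), compared with~\cite{PS},
is that $\OT$-stability is assumed only for the algebra, not for the action.
The existence of lifts of actions on general primitive ideal spaces
is treated in~\cite{Pg},
and the classification of actions on simple stably finite algebras
in~\cite{Gr}.

The deepest result we quote is the equivariant $\OT$-embedding theorem
of~\cite{PS}.
Unlike \cite{Gb2} and~\cite{GS},
we use no stable uniqueness theorem.
(For such theorems, see \cite{GS2} and~\cite{Sz3}.)
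Instead, we assign to a Kasparov module an index
in the $K_0$-group of an algebra of asymptotic intertwiners,
and prove its homotopy invariance with a shift operator.
Uniqueness of morphisms then follows from Cuntz's theorem
on properly infinite projections.
Several ingredients are adapted from earlier work.
Asymptotic commutants are central in the approaches
of Kirchberg~\cite{Kb}, Phillips~\cite{Ph}, and Gabe~\cite{Gb2}.
The averaging in Lemma~\ref{L_Dom} follows \cite{GS} and~\cite{PS}.
The noncomplemented submodule in the proof of Theorem~\ref{T_Ex}
is a module version of the key lemma of~\cite{Gb2}.
The separation argument in Lemma~\ref{L_HB}
is in the spirit of \cite{AH} and~\cite{KR},
and the removal of cross terms in Theorem~\ref{T_Free}
is related to~\cite{KS}.

Section~\ref{S_Corr} contains definitions and quoted results.
The basic approximation lemma is in Section~\ref{S_Dom}.
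Sections \ref{S_Uniq} and~\ref{S_Ex} deal with uniqueness and existence
of morphisms,
and Section~\ref{S_Main} combines them to get~(\ref{I_Cl}).
We prove~(\ref{I_Fr}) in Section~\ref{S_Free},
and (\ref{I_Z}) and~(\ref{I_O2}) in Section~\ref{S_Min}.

Ideals are closed and two sided.
The letter $G$ always denotes a second countable locally compact group,
and a \emph{$G$-algebra} is a separable C*-algebra
with a continuous action of~$G$.
Hilbert modules are countably generated,
and inner products are linear in the second variable.

\section{Correspondences over the primitive ideal space}\label{S_Corr}

In this section we describe the actions to be classified and their invariant.

\begin{ntn}
For $G$-Hilbert modules $E$ and~$E'$,
we write $\Ls (E, E')$ and $\K (E, E')$
for the adjointable and the compact operators,
and $g (T) = g T g^{-1}$ for $T \in \Ls (E, E')$.
We set $E^{\infty} = \ell^2 \otimes E$ and $\K = \K (\ell^2)$.
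We let $\ld$ be the representation of $G$
on $H_G = L^2 (G) \otimes \ell^2$ by left translation.

For a $G$-algebra $(A, \af)$,
let $A_{\infty}$ be the algebra of bounded sequences $(a_n)$
for which the functions $g \mapsto \af_g (a_n)$ are equicontinuous,
modulo null sequences.
Let $F (A)$ be the quotient of $A_{\infty} \cap A'$
by the annihilator of~$A$.
The unitization of $A$ is~$A^{+}$.

A \emph{cocycle morphism} $(A, \af) \to (B, \bt)$
is a homomorphism $\ph \colon A \to B$
together with a strictly continuous unitary $\bt$-cocycle $u$ in $M (B)$
such that $\Ad (u_g) \circ \bt_g \circ \ph = \ph \circ \af_g$.
It is a \emph{cocycle conjugacy} if $\ph$ is bijective.
Equivalently, $B$ is made into a $G$-Hilbert $B$-module
by $g \xi = u_g \bt_g (\xi)$,
and $A$ acts equivariantly on this module by compact operators.
\end{ntn}

\begin{dfn}\label{D_Adm}
Let $(A, \af)$ be a $G$-algebra.
\begin{enumerate}
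\item
The action is \emph{amenable}
if there are $\zt_n \in C_{\mathrm{c}} (G, A)$,
of norm at most~$1$ in $L^2 (G, A)$,
such that for all $a \in A$ and all compact $K \subset G$,
\[
\la \zt_n, \zt_n \ra a \to a,
\qquad
\| a \zt_n - \zt_n a \| \to 0,
\qquad
\sup_{g \in K} \| (g \zt_n - \zt_n) a \| \to 0.
\]
\item
The action is \emph{isometrically shift-absorbing}
if there is an equivariant linear map $s \colon H_G \to F (A)$
such that $s (\xi)^* s (\et) = \la \xi, \et \ra 1$ for all $\xi, \et \in H_G$.
\item
We call $(A, \af)$ \emph{admissible}
if $A$ is nuclear and $\af$ has both of these properties.
\end{enumerate}
\end{dfn}

For the first condition, see~\cite{OS}.
It holds for every action of an amenable group.
For $G \neq \{ 1 \}$,
the second agrees with Definition~3.7 of~\cite{GS},
by Proposition~3.8 there.
For $G = \{ 1 \}$, it says that $A$ is $\OI$-stable.
We use it in the following form.
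Given $e_1, \ldots, e_m \in H_G$,
there are bounded sequences $(s_{k, n})_n$ in~$A$
such that, for all $a \in A$ and uniformly for $g$ in compact sets,
\begin{equation}\label{Eq_Shift}
\| s_{k, n} a - a s_{k, n} \| \to 0
\qquad \text{and} \qquad
s_{k, n}^* \, a \, \af_g (s_{l, n}) \to \la e_k, \ld_g e_l \ra a.
\end{equation}

We will need the following three results.

\begin{thm}[Section~3 of~\cite{GS}]\label{T_OI}
If $(A, \af)$ is admissible,
then $\af$ is cocycle conjugate to $\af \otimes \id_{\OI}$.
\end{thm}

\begin{thm}[Theorem~3.3 of~\cite{Gb1}; compare~\cite{KR}]\label{T_Gabe}
Let $A$ be a nuclear C*-algebra,
let $\theta \colon A \to L$ be a homomorphism,
and let $\rho \colon A \to L$ be completely positive.
Suppose that, for each ideal $I \subset A$,
the set $\rho (I)$ lies in the ideal generated by $\theta (I)$.
Then $\rho$ is a pointwise norm limit of maps
$a \mapsto \sum_{i = 1}^m c_i^* \theta (a) c_i$ with $c_i \in L$.
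\end{thm}

\begin{thm}[The existence theorem of~\cite{PS}]\label{T_PS}
Let $(A, \af)$ and $(B, \bt)$ be admissible,
and give $\OT$ the trivial action.
Let $\Phi$ be an equivariant order isomorphism
from the ideal lattice of $A \otimes \OT$ to that of $B \otimes \OT$.
Then there is a cocycle morphism $\ph \colon A \otimes \OT \to B \otimes \OT$
such that $\ph (I)$ generates $\Phi (I)$ for every ideal~$I$.
\end{thm}

\begin{dfn}\label{D_Corr}
Let $G$ act on a topological space~$X$.
A \emph{$G$-algebra over~$X$} is a $G$-algebra $(B, \bt)$
with ideals $B (U)$, for $U \subset X$ open,
which increase with~$U$
and satisfy $B (\varnothing) = 0$, $B (X) = B$, and $\bt_g (B (U)) = B (g U)$.

Let $A$ and $B$ be $G$-algebras over~$X$.
A \emph{correspondence} from $A$ to~$B$
is a $G$-Hilbert $B$-module~$E$
with an equivariant homomorphism $A \to \Ls (E)$
such that $\la E, A (U) E \ra \subset B (U)$ for all~$U$.
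It is \emph{proper} if $A$ acts by compact operators.
It is a \emph{full morphism} if it is proper,
$A E$ is dense in~$E$,
and $\la E, A (U) E \ra$ spans a dense subspace of $B (U)$ for all~$U$.
\end{dfn}

Every $G$-algebra~$A$ is a $G$-algebra over $\Prim (A)$.
If $B$ is a $G$-algebra over~$X$,
so is $I B = C ([0, 1], B)$, with $I B (U) = C ([0, 1], B (U))$.

\begin{dfn}\label{D_KK}
Let $E$ and $E'$ be correspondences from $A$ to~$B$,
and let $T \in \Ls (E, E')$.
We call $T$ \emph{locally compact}
if $T a$ and $a T$ are compact for all $a \in A$.
We call $T$ \emph{pseudolocal}
if, for all $a \in A$, the operators $T a - a T$ and $(g (T) - T) a$ are compact,
the latter depending norm continuously on~$g$.

A \emph{Kasparov module} is a triple $(E_{+}, E_{-}, F)$,
in which $E_{\pm}$ are correspondences,
$F \in \Ls (E_{+}, E_{-})$ is pseudolocal,
and $F^* F - 1$ and $F F^* - 1$ are locally compact.
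A \emph{homotopy} is a Kasparov module from $A$ to~$I B$.
The set of homotopy classes is $KK^G (X; A, B)$.
A proper correspondence $E$ has the class $[E] = [E, 0, 0]$.
\end{dfn}

This is Kasparov's definition~\cite{Ks},
with the extra requirement that modules respect ideals as in~\cite{Kb}.
The requirement does not involve the operator~$F$,
and it passes to direct sums, invariant submodules, and tensor products.
Kasparov's constructions therefore apply unchanged.
Thus $KK^G (X; A, B)$ is a group,
the Kasparov product makes $KK^G (X; -, -)$ a category,
and tensoring with~$A$ takes $KK^G$-equivalences
to $KK^G (X)$-equivalences.

\section{Approximate intertwiners}\label{S_Dom}

In this section and the next,
$(A, \af)$ is admissible, $X = \Prim (A)$,
and $B$ is an arbitrary $G$-algebra over~$X$.
We show that a full morphism approximately contains every correspondence.

\begin{lem}\label{L_Dom}
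Let $\Th$ be a full morphism and let $E$ be a correspondence,
both from $A$ to~$B$.
Let $S \subset A$, $K \subset G$, and $\Omega \subset \K (E)$ be compact,
and let $\ep > 0$.
Then there is a contraction $V \in \K (E, \Th)$ such that,
for $a \in S$, $g \in K$, and $k \in \Omega$,
\begin{equation}\label{Eq_Dom}
\| V a - a V \| < \ep,
\qquad
\| (g (V) - V) a \| < \ep,
\qquad
\| (1 - V^* V) a k \| < \ep.
\end{equation}
\end{lem}

\begin{proof}
We may take $S$ and $\Omega$ to be finite.
By the C*-identity,
$\| V \|$ and the three norms in~(\ref{Eq_Dom})
depend continuously on the \emph{coefficients} $V^* b \, g (V) \in \K (E)$,
for $g \in K \cup \{ 1 \}$ and finitely many $b \in A^{+}$.
So we may replace an operator by one with nearly the same coefficients,
even if its range is in a different correspondence,
and then rescale it to be a contraction.

We first ignore the group,
and claim that there are contractions $v_n \in \K (E, \Th^{\infty})$ with
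\begin{equation}\label{Eq_vn}
\| v_n a - a v_n \| \to 0
\qquad \text{and} \qquad
\| (1 - v_n^* v_n) a k \| \to 0
\end{equation}
for all $a \in A$ and $k \in \K (E)$.
Let $(e_n)$ be an approximate identity for~$A$,
and let $(h_n)$ be an approximate identity for $\K (E)$
which is quasicentral for~$A$.
The operators $e_n h_n$ satisfy~(\ref{Eq_vn}).
Set $L = \K (E \oplus \Th)$,
let $\theta \colon A \to L$ be the action on the second summand,
and set $\rho (a) = h_n a h_n \in \K (E) \subset L$.
Since $\Th$ is a full morphism,
$\theta (A (U))$ generates the ideal of~$L$ corresponding to $B (U)$,
and this ideal contains $\rho (A (U))$.
By Theorem~\ref{T_Gabe},
there is $c \in \K (E, \Th^{\infty})$ such that $c^* a c$
is as close as we like to $h_n a h_n$ on a given finite subset of~$A$.
Then $v_n = e_n c$ and $e_n h_n$
have nearly the same coefficients at $g = 1$,
and the claim follows.

Next we average.
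Let $\zt$ be a term of the sequence in the definition of amenability.
Define contractions
\[
T \colon E \to L^2 (G, E)
\qquad \text{and} \qquad
\widetilde{v}_n \colon L^2 (G, E) \to L^2 (G, \Th^{\infty})
\]
by $(T \xi) (g) = \zt (g) \xi$ and $(\widetilde{v}_n \et) (g) = g (v_n) \et (g)$.
For suitable~$\zt$, the operator $T$ satisfies~(\ref{Eq_Dom}).
The operator $\widetilde{v}_n$ is $G$-invariant.
Since $\zt$ has compact support,
(\ref{Eq_vn}) gives
\[
\| (\widetilde{v}_n a - a \widetilde{v}_n) T \| \to 0
\qquad \text{and} \qquad
\| (1 - \widetilde{v}_n^* \widetilde{v}_n) T a k \| \to 0.
\]
For large~$n$,
the compact operator $W = \widetilde{v}_n T$
from $E$ to $L^2 (G, \Th^{\infty}) = H_G \otimes \Th$
therefore satisfies~(\ref{Eq_Dom}).

Finally, after a small perturbation,
$W = \sum_{j = 1}^m e_j' \otimes w_j$
with $e_j' \in H_G$ and $w_j \in A \cdot \K (E, \Th)$.
Take $s_{j, n}$ as in~(\ref{Eq_Shift}) for $e_1', \ldots, e_m'$,
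and set $V_n = \sum_j s_{j, n} w_j$.
For $b \in A^{+}$, uniformly on compact subsets of~$G$,
\[
V_n^* b \, g (V_n)
 \to \sum_{j, l} \la e_j', \ld_g e_l' \ra \, w_j^* b \, g (w_l)
 = W^* b \, g (W).
\]
So a rescaling of some $V_n$ is the required operator.
\end{proof}

\begin{dfn}\label{D_AC}
A bounded norm continuous path $(T_t)_{t \geq 0}$ in $\Ls (E, E')$
is \emph{asymptotically central} if
\[
\| T_t a - a T_t \| \to 0
\qquad \text{and} \qquad
\sup_{g \in K} \| (g (T_t) - T_t) a \| \to 0
\]
as $t \to \infty$, for all $a \in A$ and all compact $K \subset G$.
It is \emph{null} if $\| T_t a \| + \| a T_t \| \to 0$ for all $a \in A$.
\end{dfn}

Null paths are asymptotically central,
since $\{ \af_g^{-1} (a) \colon g \in K \}$ is compact.

\begin{lem}\label{L_Paths}
On every full morphism there are asymptotically central paths
$r_1 (t)$ and $r_2 (t)$ of isometries with orthogonal ranges.
\end{lem}

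\begin{proof}
It is enough to find such paths in $M (A)$.
By Theorem~\ref{T_OI},
we may assume that $A = A_0 \otimes \bigotimes_{n = 1}^{\infty} \OI$,
with a cocycle perturbation of an action on~$A_0$.
Let $s_1, s_2, \ldots$ be the generators of~$\OI$.
In $\OI \otimes \OI$, the pairs
\[
(s_i \otimes 1)_{i = 1, 2},
\qquad
(s_{i + 2} \otimes s_i)_{i = 1, 2},
\qquad
(1 \otimes s_{i + 2})_{i = 1, 2},
\qquad
(1 \otimes s_i)_{i = 1, 2}
\]
are successively joined by rotations,
because any two consecutive pairs give four isometries with orthogonal ranges.
We can thus move $(s_1, s_2)$ continuously out along the tensor factors.
The resulting paths asymptotically commute with~$A$.
If $u$ is the cocycle,
they asymptotically commute with $u_g^* a$, uniformly on compact sets,
and so they are asymptotically central.
\end{proof}

\section{Full morphisms: uniqueness}\label{S_Uniq}

We now show that the class of a full morphism in $KK^G (X; A, B)$
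determines it asymptotically.

\begin{dfn}
Let $\cM (E, E')$ be the space of asymptotically central paths
in $\Ls (E, E')$, modulo null paths.
Let $\cJ (E, E')$ be the set of classes of paths of compact operators.
We abbreviate $\cM (E, E)$ and $\cJ (E, E)$ to $\cM (E)$ and $\cJ (E)$.
\end{dfn}

The spaces $\cM (E, E')$ form a C*-category, in which $\cJ$ is an ideal.
Let $(e_t)$ be a continuous approximate identity for~$A$.
If $(T_t)$ is asymptotically central,
then $(T_t - T_t e_t)$ is null.
So $\cJ$ contains the class of every asymptotically central path
of locally compact operators.
In particular, $\cJ (E) = \cM (E)$ when $E$ is proper.

\begin{lem}\label{L_Full}
Let $\Th$ be a full morphism and let $E$ be a correspondence.
Then $1_{\Th}$ is a full and properly infinite projection
in $\cJ (E \oplus \Th)$.
\end{lem}

\begin{proof}
Proper infiniteness follows from Lemma~\ref{L_Paths}.
For fullness, let $(T_t)$ be an asymptotically central path
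in $\K (E \oplus \Th)$.
Choose $V_n \in \K (E \oplus \Th, \Th)$ by Lemma~\ref{L_Dom},
with $\ep = 2^{-n}$, with $\Omega = \{ T_t \colon t \leq n + 1 \}$,
and with $S$ and $K$ increasing to a dense subset of~$A$ and to~$G$.
For $t = n + \tau$, with $n$ even and $0 \leq \tau \leq 1$, set
\[
V (t) = (1 - \tau)^{1/2} r_1 (t) V_n + \tau^{1/2} r_2 (t) V_{n + 1}.
\]
For odd~$n$, interchange $r_1$ and~$r_2$.
This path is asymptotically central,
and $V (t)^* V (t)$ is a convex combination
of $V_n^* V_n$ and $V_{n + 1}^* V_{n + 1}$.
Hence $(1 - V (t)^* V (t)) a T_t \to 0$ for all $a \in A$.
That is, $T = V^* 1_{\Th} V T$ in $\cJ (E \oplus \Th)$.
\end{proof}

Fix a full morphism~$\Th$.
The inclusion of a full corner is an isomorphism on~$K_0$.
So, for each~$E$, we get a homomorphism
\[
\kappa \colon K_0 (\cJ (E)) \to K_0 (\cJ (E \oplus \Th)) \cong K_0 (\cM (\Th)).
\]
These maps are compatible with inclusions of direct summands,
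and $\kappa$ is the identity for $E = \Th$.

Let $x = (E_{+}, E_{-}, F)$ be a Kasparov module.
By Lemma~1.4 of~\cite{Ks} and linear interpolation,
$\K (E_{-})$ has a continuous approximate identity $(h_t)$
which is quasicentral for~$A$
and asymptotically invariant, uniformly on compact subsets of~$G$.
The path $F_t = (1 - h_t) F$ is then asymptotically central.
Its class $\widehat{F} \in \cM (E_{+}, E_{-})$ is unitary modulo~$\cJ$.
Modulo~$\cJ$, it is the same as the class
of any other asymptotically central path of compact perturbations of~$F$.
So $\widehat{F}$ has a well defined index in $K_0 (\cJ (E_{+} \oplus E_{-}))$.
Let
\[
\ind (x) \in K_0 (\cM (\Th))
\]
be the image of this index under~$\kappa$.
If $E$ is proper, then $\ind (E, 0, 0) = \kappa ([1_E])$.

\begin{lem}\label{L_Htpy}
Homotopic Kasparov modules have the same index.
\end{lem}

\begin{proof}
The module $I \Th = C ([0, 1], \Th)$ is a full morphism from $A$ to~$I B$.
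So a homotopy has an index in $K_0 (\cM (I \Th))$.
By naturality,
the indices of its endpoints are the images of this class
under $\ev_0$ and~$\ev_1$.
It thus suffices to show that $[\ev_0 (p)] = [\ev_1 (p)]$ in $K_0 (\cM (\Th))$
for every projection $p \in M_k (\cM (I \Th))$.

Represent $p$ by a path of selfadjoint elements
$p_t \in C ([0, 1], \K (\Th^k))$.
Choose a continuous function $N \colon [0, \infty) \to [1, \infty)$
such that $\| p_t (s) - p_t (s') \| \leq (1 + t)^{-1}$
whenever $| s - s' | \leq N (t)^{-1}$.
On $Z = \ell^2 (\Z_{\geq 0}) \otimes \Th^k$,
let $P_t$ be the diagonal operator whose $i$th entry is
\[
p_t \big( \min ( i / N (t), \, 1 ) \big).
\]
This path is norm continuous and asymptotically central,
and it defines a projection $P \in \cM (Z)$.
By the choice of~$N$, it commutes in $\cM (Z)$ with the unilateral shift~$S$.
The same is true of $P' = 1 \otimes \ev_1 (p)$.
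Therefore
\[
T = S P + 1 - P
\qquad \text{and} \qquad
T' = S P' + 1 - P'
\]
are isometries in $\cM (Z)$, with
\[
1 - T T^* = e_{0, 0} \otimes \ev_0 (p)
\qquad \text{and} \qquad
1 - T' (T')^* = e_{0, 0} \otimes \ev_1 (p).
\]
For each~$t$, only finitely many entries of $P_t$ differ from $p_t (1)$.
So $T - T' \in \cJ (Z)$,
and $T$ and $T'$ have the same index in $K_0 (\cJ (Z))$.
Now apply~$\kappa$.
\end{proof}

\begin{thm}\label{T_Uniq}
Let $A$ be admissible,
and let $B$ be a $G$-algebra over $X = \Prim (A)$.
Let $E_0$ and $E_1$ be full morphisms from $A$ to~$B$
such that $[E_0] = [E_1]$ in $KK^G (X; A, B)$.
Then $\cM (E_0, E_1)$ contains a unitary.
\end{thm}

\begin{proof}
Take $\Th = E_0$.
By Lemma~\ref{L_Htpy},
the projections $1_{E_0}$ and $1_{E_1}$
have the same class in $K_0 (\cM (E_0 \oplus E_1))$.
By Lemma~\ref{L_Full}, both are full and properly infinite.
Such projections are Murray-von Neumann equivalent,
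by Section~1 of~\cite{Cu}.
\end{proof}

\section{Full morphisms: existence}\label{S_Ex}

In this section, $A$ and $B$ are both admissible,
and their primitive ideal spaces are equivariantly identified with~$X$.
We show that every Kasparov module is homotopic to a full morphism.

\begin{lem}\label{L_Theta}
There are a full morphism $\Th$ from $A$ to~$B$
and $G$-invariant isometries $t_1, t_2 \in \Ls (\Th)$
which commute with~$A$ and satisfy $t_1 t_1^* + t_2 t_2^* = 1$.
\end{lem}

\begin{proof}
A nonunital embedding $\OT \to \OI$ and Theorem~\ref{T_OI}
give a cocycle morphism $B \otimes \OT \to B$
which induces an equivariant isomorphism of ideal lattices.
By Theorem~\ref{T_PS},
there is a cocycle morphism $A \otimes \OT \to B \otimes \OT$
such that the composite sends $A (U) \otimes \OT$
to a set which generates $B (U)$, for every~$U$.
Form the tensor product of the two associated modules,
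and let $\Th$ be the submodule on which $A \otimes \OT$ acts nondegenerately.
Let $t_1$ and $t_2$ be given by the generators of $1 \otimes \OT$.
\end{proof}

The next lemma is a form of Voiculescu's theorem.

\begin{lem}\label{L_Voic}
Let $\Th$ be a full morphism and let $E$ be a correspondence.
Then there is a pseudolocal operator $V \in \Ls (E, \Th^{\infty})$
such that $V^* V - 1$ is locally compact.
\end{lem}

\begin{proof}
Let $(a_j)$ be a dense sequence in~$A$,
and let $K_1 \subset K_2 \subset \cdots$ be compact sets
whose interiors cover~$G$.
Take square roots of successive differences
in a sufficiently quasicentral and invariant approximate identity.
This gives positive $d_n \in \K (E)$ with $\sum_n d_n^2 = 1$ strictly,
such that
\[
\sum_n \| d_n a_j - a_j d_n \| < \infty
\qquad \text{and} \qquad
\sum_n \sup_{g \in K_j} \| g (d_n) - d_n \| < \infty
\]
for all~$j$.
Choose $V_n$ by Lemma~\ref{L_Dom},
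with $S = \{ a_1, \ldots, a_n \}$, $K = K_n$, $\Omega = \{ d_n \}$,
and $\ep = 2^{-n}$.
Then $V \xi = (V_n d_n \xi)_n$ defines an adjointable contraction.
For $a = a_j$, each of
\[
V a - a V,
\qquad
(g (V) - V) a,
\qquad
(1 - V^* V) a = \sum_n d_n (1 - V_n^* V_n) d_n a
\]
is the sum of a norm convergent series of compact operators.
The second series has continuous terms,
and converges uniformly on compact subsets of~$G$.
The conclusion follows by density.
\end{proof}

\begin{thm}\label{T_Ex}
Every element of $KK^G (X; A, B)$ is the class of a full morphism.
\end{thm}

\begin{proof}
Let $\Th$ be as in Lemma~\ref{L_Theta}, and set $Z = \Th^{\infty}$.
Let $x = [E_{+}, E_{-}, F_0]$.

We claim that $x = [Z, Z, W]$ for some~$W$.
Set $E = E_{+}^{\infty} \oplus E_{-}^{\infty}$.
Adding the degenerate module $(E, E, 1)$,
and using $E_{\pm} \oplus E \cong E$,
we get $x = [E, E, F]$ for some~$F$.
Take $V \colon E \to Z$ as in Lemma~\ref{L_Voic},
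and set $W = V F V^* + 1 - V V^*$.
On $E \oplus Z$, the operators
\[
R_{\theta} = 1 + (\cos \theta - 1) (V^* V + V V^*) + (\sin \theta) (V - V^*)
\]
are pseudolocal, and unitary modulo locally compact operators.
So $R_{\theta} (F \oplus 1) R_{\theta}^*$, for $0 \leq \theta \leq \pi / 2$,
is an operator homotopy from $F \oplus 1$
to a locally compact perturbation of $1 \oplus W$.
This gives the claim.

Define subspaces of $\Ls (Z) \oplus A$ by
\[
D = \{ (T, a) \colon T - a \in \K (Z) \}
\qquad \text{and} \qquad
N = \{ (T, a) \colon T - W^* a \in \K (Z) \}.
\]
Since $W$ is pseudolocal,
$G$ acts continuously on both.
Then $D$ is a $G$-algebra,
and $N$ is a $G$-Hilbert $D$-module,
with $\la (T, a), (T', a') \ra = (T^* T', a^* a')$.
The algebra $A$ acts on~$N$ by $b (T, a) = (b T, b a)$.
This action is nondegenerate.
It is also by compact operators,
since the closed span of $N N^*$ is~$D$, which contains $(b, b)$.

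The map $(\xi_n)_{n \geq 0} \mapsto \sum_n t_2^n t_1 \xi_n$
preserves inner products and commutes with $A$ and~$G$.
We use it to regard $Z$ as a closed submodule of~$\Th$.
The submodule is not complemented,
but every $k \in \K (Z)$ has a canonical extension
$\widetilde{k} \in \K (\Th)$, with range in~$Z$.
Define equivariant homomorphisms $\sm_{\pm} \colon D \to \K (\Th)$ by
\[
\sm_{+} (T, a) = a + \widetilde{T - a}
\qquad \text{and} \qquad
\sm_{-} (T, a) = a.
\]
Both leave $Z$ invariant, and they restrict there to $T$ and~$a$.
So they act pointwise on the Hilbert $I B$-module
\[
Y = \{ f \in C ([0, 1], \Th) \colon f (0) \in Z \}.
\]
Call the resulting bimodules $Y_{+}$ and~$Y_{-}$.
The difference of the two actions of an element of~$D$
is a constant function with value in $\K (Z)$, and is compact on~$Y$.
Thus $(Y_{+}, Y_{-}, 1)$ is an equivariant Kasparov module from $D$ to~$I B$.
Its Kasparov product with~$N$ is
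\[
y = (N \otimes_D Y_{+}, \, N \otimes_D Y_{-}, \, F'),
\]
in which $F'$ is a connection for the operator~$1$.

We check that these modules respect ideals.
Let $b \in A (U)$ and $n, n' \in N$,
and write $\la n, b n' \ra = (T, a)$.
Then $a \in A (U)$, and $T$ has range in $Z B (U)$.
So the compact operator $T - a$ has range in $Z B (U)$,
and the same is true of its extension to~$\Th$.
Hence $\sm_{\pm} (T, a)$ has range in $\Th B (U)$, as required.
Thus $y$ is a homotopy in the sense of Definition~\ref{D_KK}.

At~$1$, the two modules of~$y$ are $P = N \otimes_{\sm_{+}} \Th$
and $N \otimes_{\sm_{-}} \Th \cong \Th$.
Both are proper, so the class of this endpoint is $[P] - [\Th]$.
At~$0$, the two modules are identified with~$Z$ by
\[
(T, a) \otimes \xi \mapsto T \xi
\qquad \text{and} \qquad
(T, a) \otimes \xi \mapsto a \xi.
\]
The connection condition there
says that $\ev_0 (F') T - a$ is compact for $(T, a) \in N$.
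Taking $T = W^* a$, we see that $\ev_0 (F') - W$ is locally compact.
So the class of this endpoint is~$x$.

Since $\Th \cong \Th \oplus \Th$, we have $[\Th] = 0$.
Therefore $x = [P \oplus \Th]$, and $P \oplus \Th$ is a full morphism.
\end{proof}

\section{The classification theorem}\label{S_Main}

It remains to pass from correspondences to homomorphisms
and to run an intertwining argument.

Suppose $A$ and $B$ are stable, and let $E$ be a full morphism.
As a Hilbert $B$-module,
$E \cong A \otimes_A E \cong E^{\infty}$.
Since $E$ is full,
Proposition~7.4 of~\cite{Ln} gives $E \cong B^{\infty} \cong B$.
Thus $E$ is given by a nondegenerate cocycle morphism.

\begin{ntn}
For a nondegenerate cocycle morphism $\ph$ with cocycle~$u$,
set $\ph_g (a) = \ph (a) u_g$.
Composition is then given by $(\ps \ph)_g = \ps_g \circ \ph_g$.
For a unitary $w \in M (B)$, define $w \cdot \ph$ by
\[
(w \cdot \ph)_g (a) = w \ph_g (a) \bt_g (w)^*.
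\]
This operation preserves the distances $\| \ph_g (a) - \ph_g' (a) \|$,
and $\ph \circ (v \cdot \ps) = \ph (v) \cdot (\ph \ps)$.
Convergence of cocycle morphisms means convergence of each $\ph_g (a)$,
uniformly for $g$ in compact sets.
We write $\ph \sim \ph'$ if $w_t \cdot \ph \to \ph'$
for some norm continuous path of unitaries $(w_t)_{t \geq 0}$.
\end{ntn}

If $\ph \sim \ph'$,
then $\ph (I)$ and $\ph' (I)$ generate the same ideal for every~$I$,
and the path gives a homotopy parametrized by $[0, \infty]$.

\begin{lem}\label{L_Unitary}
Let $A$ be admissible, and let $A$ and $B$ be stable.
If $\ph$ and $\ph'$ are full morphisms
with the same class in $KK^G (X; A, B)$, then $\ph \sim \ph'$.
\end{lem}

\begin{proof}
Represent the unitary of Theorem~\ref{T_Uniq}
by a path of contractions $T_t \in B$.
Since $B \cong B \otimes \K$,
there are norm continuous paths of isometries $s_1 (t), s_2 (t) \in M (B)$
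with $s_1 s_1^* + s_2 s_2^* = 1$ and $s_1 (t) \to 1$ strictly.
Reparametrizing these paths,
we may assume that $\| s_1 (t) T_t - T_t \|$
and $\| T_t s_1 (t)^* - T_t \|$ tend to zero.
Omitting~$t$, define a path of unitaries by
\[
w = s_1 T s_1^* - s_1 (1 - T T^*)^{1/2} s_2^*
    + s_2 (1 - T^* T)^{1/2} s_1^* + s_2 T^* s_2^*.
\]
Since $(1 - T^* T) \ph (a) \to 0$ and $\ph' (a) (1 - T T^*) \to 0$,
the path $w - T$ is null.
So $w$ is asymptotically central.
If $u$ and $u'$ are the cocycles,
then $g (w) = u_g' \bt_g (w) u_g^*$.
Asymptotic centrality therefore says exactly that $w_t \cdot \ph \to \ph'$.
\end{proof}

The following intertwining lemma is due to Szab\'{o}
(Section~4 of~\cite{Sz2}).
We include the short proof in our notation.

\begin{lem}\label{L_Int}
Let $\ph \colon A \to B$ and $\ps \colon B \to A$
be nondegenerate cocycle morphisms of $G$-algebras,
with $\ps \ph \sim \id_A$ and $\ph \ps \sim \id_B$.
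Then $\ph \sim \Phi$ for some cocycle conjugacy~$\Phi$.
\end{lem}

\begin{proof}
Suppose $x_r \cdot (\ps \ph) \to \id_A$ and $y_s \cdot (\ph \ps) \to \id_B$.
Let $S \subset A$ be finite and let $K \subset G$ be compact.
Fix a large~$r$, and set $z_s = y_s \ph (x_r)^*$.
On $S \times K$,
the morphism $z_s \cdot \ph$ is close to $y_s \cdot (\ph \ps \ph)$,
and hence to~$\ph$ for all $s$ beyond some~$s_0$.
Also $z_s^* b z_s \to \ph (x_r \ps (b) x_r^*)$ for $b \in B$.
So the path $v_s = z_{s_0}^* z_s$, for $s \geq s_0$, starts at~$1$,
keeps $v_s \cdot \ph$ as close as we like to $\ph$ on $S \times K$,
and satisfies $\mathrm{dist} (v_s^* b v_s, \ph (A)) \to 0$ for all $b \in B$.

Let $(b_j)$ be dense in~$B$.
Inductively choose finite segments of such paths,
the $n$th one ending at $v^{(n)}$
and moving $\ph$ by less than $2^{-n}$ on $S_n \times K_n$.
With $w_n = v^{(1)} \cdots v^{(n)}$, arrange that
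\[
\| w_n^* b_j w_n - \ph (a_{j, n}) \| < 2^{-n}
\]
for $j \leq n$ and suitable $a_{j, n} \in A$.
Here the finite sets $S_n$ increase, have dense union,
and satisfy $a_{j, n} \in S_{n + 1}$,
while the interiors of the increasing compact sets $K_n$ cover~$G$.
Concatenation gives a path $(w_t)$
such that $(w_t \cdot \ph)_g (a)$ converges, uniformly on compact sets.
The limit at $g = 1$ is an injective homomorphism~$\Phi$,
and $\| \Phi (a_{j, n}) - b_j \| < 2^{1 - n}$, so $\Phi$ is surjective.
It follows that the cocycles of $w_t \cdot \ph$ converge strictly,
uniformly on compact sets.
Their limit makes $\Phi$ a cocycle conjugacy.
\end{proof}

\begin{thm}\label{T_Main}
Let $G$ be a second countable locally compact group.
Let $\af$ and $\bt$ be amenable, isometrically shift-absorbing actions of~$G$
on separable nuclear C*-algebras $A$ and~$B$.
Let $h \colon \Prim (A) \to \Prim (B)$ be an equivariant homeomorphism,
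and use it to identify both spaces with~$X$.
Let $x \in KK^G (X; A, B)$ be invertible.
Assume one of the following:
\begin{enumerate}
\item\label{T_Main_St}
$A$ and $B$ are stable.
\item\label{T_Main_Un}
$A$ and $B$ are unital, and $x$ takes $[1_A] \in K_0 (A)$ to $[1_B]$.
\end{enumerate}
Then there is a cocycle conjugacy $(A, \af) \to (B, \bt)$
which induces $h$ and has class~$x$.
\end{thm}

Conversely, any cocycle conjugacy gives such a pair $(h, x)$.

\begin{proof}[Proof of Theorem~\ref{T_Main}]
Assume~(\ref{T_Main_St}).
By Theorem~\ref{T_Ex},
$x$ and $x^{-1}$ are the classes of full morphisms $\ph$ and~$\ps$.
The composites $\ps \ph$ and $\ph \ps$ are full morphisms
which represent the identity classes.
Lemma~\ref{L_Unitary} gives $\ps \ph \sim \id_A$ and $\ph \ps \sim \id_B$.
By Lemma~\ref{L_Int}, $\ph \sim \Phi$ for a cocycle conjugacy~$\Phi$.
Then $\Phi (A (U)) = B (U)$ for all~$U$, and $[\Phi] = [\ph] = x$.

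Assume~(\ref{T_Main_Un}).
The stable case, applied to $A \otimes \K$ and $B \otimes \K$,
gives an equivariant $A$--$B$ imprimitivity bimodule~$E$
which induces $h$ and has class~$x$.
As a Hilbert $B$-module,
$E$ is given by a full projection over~$B$ whose $K_0$-class is $[1_B]$.
This projection and $1_B$ are properly infinite,
since $A$ and $B$ are $\OI$-stable.
So they are equivalent, by~\cite{Cu}.
Thus $E \cong B$, and $E$ is given by a cocycle conjugacy.
\end{proof}

\begin{rmk}\label{R_S}
Let $\mathcal{E} (H_G) \cong \OI$ be the algebra
generated by a linear map $s$ on~$H_G$
with $s (\xi)^* s (\et) = \la \xi, \et \ra 1$,
and give it the action induced by~$\ld$.
Let $\mathcal{S}$ be its infinite tensor power.
A variant of this $G$-algebra is used in Section~6 of~\cite{KP}
to make crossed products simple.
Its action is isometrically shift-absorbing.
The inclusions of $\C$ in the finite tensor powers
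are $KK^G$-equivalences by~\cite{Pm}.
The vacuum state gives equivariant conditional expectations onto these powers,
so $\C \to \mathcal{S}$ is a $KK^G$-equivalence as well
(Section~2.4 of~\cite{MN}).

Theorem~\ref{T_Main} therefore has the following consequence.
Let $A$ and $B$ be nuclear $G$-algebras with amenable actions.
Then $A \otimes \mathcal{S} \otimes \K$ and $B \otimes \mathcal{S} \otimes \K$
are cocycle conjugate if and only if $A$ and $B$ are $KK^G (X)$-equivalent
for some equivariant identification of their primitive ideal spaces.
\end{rmk}

\section{Hereditarily free actions}\label{S_Free}

In this section $G$ is countable and discrete.
We characterize shift absorption by a condition
which can often be read off from the primitive ideal space.

\begin{dfn}\label{D_Free}
Let $\af$ be an action of $G$ on a C*-algebra~$A$.
An irreducible representation $\pi$ of~$A$ is \emph{free}
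if $\pi \circ \af_g$ is inequivalent to~$\pi$ for all $g \neq 1$.
The action is \emph{hereditarily free}
if every proper ideal of~$A$, invariant or not,
is an intersection of kernels of free irreducible representations.
\end{dfn}

An irreducible representation is free
whenever its kernel has trivial stabilizer.
For separable simple~$A$,
hereditary freeness is pointwise outerness, by the results of~\cite{Ki}.

For the next two lemmas,
fix finite sets $S \subset A$ and $K \subset G \setminus \{ 1 \}$,
and fix $\ep > 0$.
Let $\Lambda$ be the set of positive contractions $f \in A^{+}$
such that $\| f a \af_g (f) \| < \ep$ for all $a \in S$ and $g \in K$.

\begin{lem}\label{L_Exc}
Let $\pi$ be a free irreducible representation,
and let $L$ be a finite dimensional subspace of its Hilbert space.
Then there is $f \in \Lambda$ such that $\pi (f)$ is the identity on~$L$.
\end{lem}

\begin{proof}
Let $(u_i)$ be an approximate identity for the hereditary subalgebra
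\[
J = \{ x \in A \colon \pi (x) L = \pi (x^*) L = 0 \},
\]
and set $f_i = 1 - u_i$.
By Kadison transitivity,
$u_i$ increases to $1 - p$ in~$A^{**}$,
where $p$ is the projection onto~$L$ in the summand belonging to~$\pi$.
It suffices to show that $\| f_i a \af_g (f_i) \| \to 0$
for $a \in A$ and $g \neq 1$.

If this fails, there are functionals $\om_i$ of norm one
such that the functionals $x \mapsto \om_i (f_i x \af_g (f_i))$
have a weak* cluster point~$\om$ with $\om (a) \neq 0$.
Since $\om$ vanishes on $J A$ and on $A \af_g (J)$,
we get $\om (a) = \om (p a \af_g (p))$.
But $p$ and $\af_g (p)$ have orthogonal central supports,
because $\pi$ is free.
So $\om (a) = 0$, a contradiction.
\end{proof}

\begin{lem}\label{L_HB}
Suppose that $A$ is separable and nuclear, and that $\af$ is hereditarily free.
Then $\id_A$ is a pointwise norm limit of maps of the form
\[
a \mapsto \sum_{i = 1}^m b_i^* f_i a f_i b_i,
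\]
with $f_i \in \Lambda$, $b_i \in A$, and $\sum_i b_i^* b_i \leq 1$.
\end{lem}

\begin{proof}
These maps form a convex set of contractions,
so it is enough to approximate $\id_A$ pointwise weakly.
Any finite subset of~$A^*$ consists of normal functionals
on the weak closure $M$ of~$A$ in some separable representation.
Put $M$ in standard form on~$H$,
with a cyclic and separating unit vector $\xi$ in the natural cone.
We suppress the map $A \to M$.
The functionals $x \mapsto \la \xi, x y \xi \ra$, for $y \in M'$,
are dense in~$M_*$.
By Kaplansky's density theorem,
it therefore suffices to find $f_i \in \Lambda$ and $b_i \in M$,
with $\sum_i b_i^* b_i \leq 1$, such that
\begin{equation}\label{Eq_HB}
\sum_i \la f_i b_i \xi, \, a y f_i b_i \xi \ra
\quad \text{is close to} \quad
\la \xi, a y \xi \ra
\end{equation}
for finitely many given $a \in A$ and $y \in M'$.

Let $Q$ be the closed span of $A M'$.
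It is a C*-algebra whose multiplier algebra contains $A^{+}$ and~$M'$.
Recall that weak* convergence of states of~$Q$ to a state
implies convergence on multipliers.

We claim that the representations of~$Q$ of the form $\pi \otimes \sm$,
with $\pi$ a free irreducible representation of~$A$
and $\sm$ a representation of~$M'$,
are a faithful family.
Let $\rho$ be an irreducible representation of~$Q$.
It gives commuting factor representations $\rho_1$ of~$A$ and $\sm$ of~$M'$.
Multiplication is then injective
on the algebraic tensor product of their ranges.
By nuclearity, $\rho (Q) \cong \rho_1 (A) \otimes \sm (M')$.
So $\pi \otimes \sm$ is a representation of~$Q$
whenever $\ker (\pi) \supset \ker (\rho_1)$.
By hereditary freeness,
the kernels of those with $\pi$ free intersect in $\ker (\rho)$.
The claim follows.

For $\et = (\et_1, \ldots, \et_m) \in H^m$,
write $\om_{\et} (x) = \sum_i \la \et_i, x \et_i \ra$.
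For $\dt > 0$, let $C_{\dt}$ be the set of states $\om_{\et}$ of~$Q$,
with $m$ arbitrary,
for which there are $f_i \in \Lambda$
with $\sum_i \| \et_i - f_i \et_i \|^2 < \dt^2$.
This set is convex, and we show that it is weak* dense in the state space.
By the claim, it is enough to approximate a state $\om$
given by a vector in the algebraic tensor product
of the spaces of $\pi$ and~$\sm$.
Lemma~\ref{L_Exc} gives $f \in \Lambda$ with $\om ((1 - f)^2) = 0$.
Since $Q$ acts faithfully on~$H$,
the state $\om$ is a limit of states~$\om_{\et}$.
Then $\sum_i \| \et_i - f \et_i \|^2 \to 0$,
so these states eventually lie in~$C_{\dt}$.

In particular, $\om_{\xi}$ is a limit of states in~$C_{\dt}$.
Their restrictions to~$M'$ converge weakly in $(M')_*$.
Taking convex combinations,
we find $\om_{\et} \in C_{\dt}$
which is within $\dt$ of $\om_{\xi}$ on the given products $a y$
and satisfies $\| (\om_{\et} - \om_{\xi}) |_{M'} \| < \dt^2$.
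Let $\xi'$ be the vector in the natural cone
which represents $\om_{\et} |_{M'}$.
The Powers-St{\o}rmer inequality (Lemma~2.10 of~\cite{Hg})
gives $\| \xi' - \xi \| < \dt$.
The map $y \xi' \mapsto (y \et_i)_i$, for $y \in M'$,
extends to a partial isometry $H \to H^m$ which intertwines~$M'$.
Its entries $b_i$ are in~$M$,
and satisfy $\sum_i b_i^* b_i \leq 1$ and $b_i \xi' = \et_i$.
Hence
\[
\sum_i \| \et_i - f_i b_i \xi \|^2 < 4 \dt^2.
\]
For small~$\dt$, this yields~(\ref{Eq_HB}).
\end{proof}

\begin{thm}\label{T_Free}
Let $\af$ be an action of a countable discrete group~$G$
on a separable nuclear $\OI$-stable C*-algebra~$A$.
Then $\af$ is isometrically shift-absorbing
if and only if it is hereditarily free.
\end{thm}

\begin{proof}
Assume that $\af$ is hereditarily free.
Fix $S$, $K$, and~$\ep$ as above.
Choose $f_1, \ldots, f_m \in \Lambda$ and $b_1, \ldots, b_m \in A$
by Lemma~\ref{L_HB}, so that
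$\| \sum_i b_i^* f_i a f_i b_i - a \| < \ep$ for $a \in S$.

We claim that there are isometries $r_1, \ldots, r_m \in F (A)$
such that $r_i^* \af_g (r_j) = 0$
whenever $i \neq j$ and $g \in K \cup \{ 1 \}$.
Since $A$ is $\OI$-stable,
every separable subset of $F (A)$ commutes with a unital copy of~$\OI$.
So for each such triple $\tau = (i, j, g)$
we can choose isometries $t_1^{\tau}, t_2^{\tau} \in F (A)$
with orthogonal ranges,
in such a way that the invariant subalgebras
generated by the different pairs commute.
Set $r_i^{\tau} = t_1^{\tau}$, set $r_j^{\tau} = \af_g^{-1} (t_2^{\tau})$,
and set $r_k^{\tau} = 1$ for all other~$k$.
Define $r_k = \prod_{\tau} r_k^{\tau}$.
Then $r_i^* \af_g (r_j)$ is a product of commuting factors,
one of which is $(t_1^{\tau})^* t_2^{\tau} = 0$.
So these isometries are as claimed.

Set $c = \sum_i r_i f_i b_i \in A_{\infty}$.
It is a contraction, and $\| c^* a c - a \| < \ep$ for $a \in S$.
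For $a \in S$ and $g \in K$, we have
\[
c^* a \af_g (c)
 = \sum_i b_i^* \big[ r_i^* \af_g (r_i) \, f_i a \af_g (f_i) \big] \af_g (b_i),
\]
which has norm less than~$\ep$.
Letting $S$, $K$, and $\ep$ vary, we obtain contractions $c_n \in A$ such that
\begin{equation}\label{Eq_cn}
c_n^* a c_n \to a
\qquad \text{and} \qquad
c_n^* a \af_g (c_n) \to 0
\end{equation}
for all $a \in A$ and $g \neq 1$.
Since
\[
(a c_n - c_n a)^* (a c_n - c_n a)
 \leq c_n^* a^* a c_n - c_n^* a^* c_n a - a^* c_n^* a c_n + a^* a \to 0,
\]
the sequence $(c_n)$ defines an isometry $v \in F (A)$,
and $v^* \af_g (v) = 0$ for $g \neq 1$.
Choose isometries $t_1, t_2, \ldots \in F (A)$ with orthogonal ranges.
Then $s (\dt_g \otimes \dt_k) = \af_g (v t_k)$
defines the map required in Definition~\ref{D_Adm}.

Conversely, assume that $\af$ is isometrically shift-absorbing.
Then there are contractions $c_n$ satisfying~(\ref{Eq_cn}).
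Let $I$ be a proper ideal,
and let $P$ be the Polish space of pure states of $A / I$.
For $a \in A$, $g \neq 1$, and $k \geq 1$,
consider the set of $\om \in P$
for which some positive contraction $f \in A$ satisfies
\[
\om (f) > 1 - 1 / k
\qquad \text{and} \qquad
\| f a \af_g (f) \| < 1 / k.
\]
It is open.
It is dense because, for any $\om \in P$,
the pure states $\om (c_n^* \cdot c_n) / \om (c_n^* c_n)$ converge to~$\om$
and eventually belong to it, with $f = c_n c_n^*$.
By the Baire Category Theorem,
a dense set of states in~$P$ lie in all these sets,
with $a$ running through a countable dense subset of~$A$.
Let $(\pi, \xi)$ be the GNS representation of such a state.
If a unitary $u$ satisfies $\Ad (u) \circ \pi = \pi \circ \af_g$
for some $g \neq 1$, then
\[
\la \xi, \pi (a) u \xi \ra
 = \lim_k \la \xi, \pi (f_k a \af_g (f_k)) u \xi \ra = 0,
\]
where $f_k$ is the contraction belonging to $(a, g, k)$.
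This is impossible, because $\pi (A)^* \xi$ is dense.
So these representations are free, and their kernels intersect in~$I$.
\end{proof}

For countable groups,
Theorem~\ref{T_Main} thus classifies all amenable hereditarily free actions
on stable or unital separable nuclear $\OI$-stable C*-algebras.

\section{Minimal actions on prime C*-algebras}\label{S_Min}

We return to the dynamical systems of~\cite{KP}.
An automorphism is \emph{minimal}
if it leaves no nontrivial ideal invariant.

\begin{prp}\label{P_Min}
A minimal automorphism $\af$ of a nonsimple prime C*-algebra
generates a hereditarily free action of~$\Z$.
\end{prp}

\begin{proof}
Suppose $P$ is a primitive ideal and $\af^n (P) = P$ for some $n > 0$.
Then $\bigcap_{k = 0}^{n - 1} \af^k (P)$ is invariant, and hence zero.
Since the algebra is prime, $P = 0$.
So every irreducible representation with nonzero kernel is free.
There are such representations, because the algebra is not simple.
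The intersection of their kernels is invariant, and hence zero.
Thus every proper ideal, including zero,
is an intersection of nonzero primitive ideals.
\end{proof}

In particular,
the free irreducible representations are dense in the spectrum,
so the action is topologically free.
This gives a positive answer to Question~6.22 of~\cite{KP}.

For single automorphisms,
the equivariant invariant can be replaced by a nonequivariant one.
Suppose that $\af \in \Aut (A)$ and $\bt \in \Aut (B)$
induce the same homeomorphism of $X = \Prim (A) = \Prim (B)$.
Twisting modules by $\af^{-1}$ on the left and by $\bt$ on the right
defines an automorphism of $KK (X; A, B)$,
which we write as $x \mapsto \bt x \af^{-1}$.

\begin{thm}\label{T_Z}
Let $A$ and $B$ be stable separable nuclear $\OI$-stable C*-algebras.
Let $\af \in \Aut (A)$ and $\bt \in \Aut (B)$
generate hereditarily free actions of~$\Z$.
(For example, let them be minimal automorphisms of nonsimple prime algebras.)
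Then $\af$ and $\bt$ are cocycle conjugate if and only if
there are an equivariant homeomorphism $\Prim (A) \cong \Prim (B) = X$
and an invertible element $x \in KK (X; A, B)$
such that $\bt x \af^{-1} = x$.
\end{thm}

\begin{proof}
Necessity is clear.
For sufficiency, use Theorem~\ref{T_Main} for the trivial group
to reduce to the case $A = B$ and $x = [\id_A]$.
Then $\bt \af^{-1} \sim \id_A$ by Lemma~\ref{L_Unitary}.
The unitary group of $M (A)$ is path connected in the strict topology.
So there is a continuous path $(\gm_t)_{t \in [0, 1]}$
of automorphisms which fix every ideal,
with $\gm_0 = \id_A$ and $\gm_1 = \bt \af^{-1}$.
Extend it to~$\R$ by setting $\gm_{t + 1} = \bt \gm_t \af^{-1}$.
Every $\gm_t$ still fixes every ideal.

Let $\tau$ be translation by~$1$ on $C_0 (\R)$.
The automorphism of $C_0 (\R, A)$ given by $\gm_t$ in the fiber over~$t$
respects the ideals $C_0 (\R, A (U))$,
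and it conjugates $\af \otimes \tau$ to $\bt \otimes \tau$.
By~\cite{Ks},
$(C_0 (\R), \tau)$ is $KK^{\Z}$-equivalent to $C_0 (\R)$ with the trivial action.
Bott periodicity now shows that
$(A, \af)$ and $(A, \bt)$ are $KK^{\Z} (X)$-equivalent.
Apply Theorems \ref{T_Free} and~\ref{T_Main}.
\end{proof}

If the algebras are $\OT$-stable, we may take $x = 0$,
and only the homeomorphism remains.
The same happens for all countable torsion free amenable groups.

\begin{thm}\label{T_O2}
Let $G$ be a countable torsion free amenable group.
Let $\af$ and $\bt$ be hereditarily free actions of~$G$
on stable separable nuclear $\OT$-stable C*-algebras $A$ and~$B$.
Then $\af$ and $\bt$ are cocycle conjugate if and only if
the induced actions on $\Prim (A)$ and $\Prim (B)$ are conjugate.
\end{thm}

\begin{proof}
By Theorem~\ref{T_Free}, both actions are isometrically shift-absorbing.
The classification theorem of~\cite{PS} gives the conclusion
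for amenable isometrically shift-absorbing actions
on stable separable nuclear algebras
which absorb the trivial action on~$\OT$.
So it suffices to show that $\af$ is cocycle conjugate
to $\af \otimes \id_{\OT}$.
By~\cite{Sz1},
this is equivalent to the existence of a unital homomorphism $\OT \to F (A)^G$.

Let $\mathcal{S}$ be as in Remark~\ref{R_S}.
It is simple, and it is admissible because $G$ is amenable.
Shift absorption and reindexing give
a unital equivariant homomorphism $\mathcal{S} \to F (A)$.
Let $D_0$ be its range.
Given~$D_n$, choose a unital copy of~$\OT$ in $F (A) \cap D_n'$,
and let $D_{n + 1}$ be generated by $D_n$ and all translates of this copy.
Then $D = \overline{\bigcup_n D_n}$ is a $G$-algebra which is $\OT$-stable,
and hence KK-equivalent to zero.
Since $G$ is amenable and has no nontrivial finite subgroups,
$D$ is $KK^G$-equivalent to zero,
by \cite{HgK} and Theorem~8.5 of~\cite{MN}.

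Apply Theorem~\ref{T_Uniq}, with $X$ a point,
to the full morphisms $D$ and $D \oplus D$ from $\mathcal{S}$ to~$D$.
The resulting unitary gives pairs of elements of~$D$
which are asymptotically $G$-invariant
and asymptotically satisfy the relations defining~$\OT$.
A diagonal argument produces a unital copy of $\OT$ in $F (A)^G$.
\end{proof}

Recall from~\cite{KP} that, for a locally compact Hausdorff space~$P$,
the space $\Xi (P)$ is $P \cup \{ \infty \}$,
with the compact subsets of~$P$ as its proper closed subsets.

\begin{cor}\label{C_KP}
Let $G$ be a countable torsion free amenable group
which acts freely on a noncompact second countable
locally compact Hausdorff space~$P$.
Let $C$ be the stable separable nuclear $\OT$-stable C*-algebra
with $\Prim (C) = \Xi (P)$.
Then, up to cocycle conjugacy,
exactly one action of $G$ on~$C$ induces the given action on $\Xi (P)$.
If $P$ has no nonempty compact invariant subset,
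the crossed product by any such action is isomorphic to $\K \otimes \OT$.
\end{cor}

\begin{proof}
Existence is Theorem~5.9 of~\cite{KP}.
Since $P$ is not compact, it is dense in $\Xi (P)$.
So every closed subset of $\Xi (P)$
is the closure of a set of points with trivial stabilizer.
Any action which induces the given one is therefore hereditarily free,
and Theorem~\ref{T_O2} gives uniqueness.
Under the last hypothesis,
Theorem~6.8 of~\cite{KP} provides one such action
whose crossed product is $\K \otimes \OT$.
Cocycle conjugate actions have isomorphic crossed products.
\end{proof}

Our proof of Theorem~\ref{T_Free} uses discreteness of the group,
and we leave the following question open.

\begin{qst}
Let $G$ be a second countable locally compact group which is not discrete,
acting on a separable nuclear $\OI$-stable C*-algebra.
Can isometric shift absorption be characterized
by a condition on representations?
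\end{qst}

\end{document}
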